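\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\D}{{\mathcal D}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\newtheorem{defi}[prop]{Definition}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Mahler's problem of intrinsic approximation]{On Mahler's problem of intrinsic approximation in missing-digit Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mahler asked how well the points of the middle-third Cantor set can be approximated by rationals $a/q$ from the same set. The divergence half of a Khintchine-type law for this problem is due to Tan, Wang and Wu, who left the convergence half open. In this paper we show that the convergence half is false. Outside a set of Hausdorff dimension at most $2/5$, every point of a missing-digit set has infinitely many intrinsic approximations with error less than $q^{-1}(\log q)^{-A}$, for every $A$. Thus the analogue of Jarn\'ik's theorem on badly approximable numbers fails too. We also prove that the number of rationals of denominator at most $Q$ in the middle-third set is not $O(Q^{\log2/\log3}(\log Q)^A)$ for any $A$. The proofs use primes modulo which the base has small order.
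\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $b\ge3$ be an integer and let $\D\subset\{0,1,\ldots,b-1\}$ have $N$ elements, where $2\le N<b$. The {\it missing-digit set}
\[
K=T(b,\D)=\left\{\sum_{k=1}^\infty x_kb^{-k}:\ x_k\in\D\right\}
\]
has Hausdorff dimension $\kappa=\log N/\log b$. Its equal-weight self-similar measure $\mu$ vanishes on every set of dimension less than $\kappa$. The classical example is the middle-third Cantor set $C=T(3,\{0,2\})$. In 1984 Mahler \cite{Mah} asked how closely the irrational points of $C$ can be approximated by the rational points of $C$. This is known as the problem of {\it intrinsic approximation}. All fractions $a/q$ below are in lowest terms.

\begin{defi}
Let $\Phi$ be a positive non-decreasing function. We write $W(\Phi)$ for the set of $x\in K$ such that
\[
\left|x-\frac aq\right|<\frac1{q\,\Phi(q)}
\]
for infinitely many $a/q\in K$. An irrational $x\in K$ is called badly approximable in $K$ if $x\notin W(c(\log q)^{1/\kappa})$ for some $c>0$.
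\end{defi}

Only large values of $q$ matter here, so we specify $\Phi$ only for large $q$. The function $(\log q)^{1/\kappa}$ comes from the Dirichlet-type theorem of Broderick, Fishman and Reich \cite{BFR}: there is $c>0$ such that every irrational point of $C$ lies in $W(c(\log q)^{1/\kappa})$.

A rational point of $C$ with preperiod $i$ and period $\ell$ can be written with denominator $3^i(3^\ell-1)$. Fishman and Simmons \cite{FS} studied the variant of Mahler's problem in which this unreduced denominator replaces $q$, and that variant is well understood. Fishman, Merrill and Simmons \cite{FMS} showed that the Dirichlet-type theorem is optimal for it. Tan, Wang and Wu \cite{TWW} proved that its set of approximable points is null or full according as
\begin{equation}\label{series}
\sum_{n=1}^\infty n\,\Phi(3^n)^{-\kappa}
\end{equation}
converges or diverges. For Mahler's original problem they deduced that $\mu(W(\Phi))=1$ when \eqref{series} diverges, which allows $\Phi(q)=(\log q)^{2/\kappa}$ but no higher power of $\log q$. The other half remained open.

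\begin{ques}\label{q1}
Let $K=C$. Does the convergence of \eqref{series} imply that $\mu(W(\Phi))=0$?
\end{ques}

On the real line, the badly approximable numbers have full dimension by Jarn\'ik's theorem. This suggests a companion question.

\begin{ques}\label{q2}
Do the points that are badly approximable in $C$ form a set of dimension $\kappa$?
\end{ques}

Both questions depend on how much cancellation occurs when a periodic expansion is reduced to lowest terms. Our main result shows that there is enough to make both answers negative. One of its assertions refers to the following statement, which goes back to Erd\H os \cite{Erd}.

\medskip
\noindent{\bf (S)} {\it For every $\beta>0$ there are $X^{1-o(1)}$ primes $p\le X$ such that $p-1$ has no prime factor larger than $X^\beta$.}

\begin{theo}\label{main}
Let $K$ be a missing-digit set. There is a set $E\subset K$ with $\dim_HE\le2/5$ such that, for every $x\in K\setminus E$ and every $A\ge1$, the inequality
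\[
\left|x-\frac aq\right|<\frac1{q\exp\big((\log\log q)^A\big)}
\]
has infinitely many solutions $a/q\in K$. If {\rm(S)} holds, then one can take $\dim_HE=0$.
\end{theo}

No other result stated in this section uses (S).

\begin{coro}\label{coromain}
Suppose that $\kappa>2/5$. Then $\mu(W((\log q)^A))=1$ for every $A>0$, and the points that are badly approximable in $K$ form a set of dimension at most $2/5$. In particular, Questions \ref{q1} and \ref{q2} have negative answers.
\end{coro}

For thicker sets, including $C$, typical points admit far better approximations.

\begin{theo}\label{double}
Suppose that $\kappa>7/12$ and $0<\theta<(12\kappa-7)/5$. Let $\Phi(q)=\exp\exp((\log\log q)^\theta)$. Then
\[
\dim_H\big(K\setminus W(\Phi)\big)\le\frac{7+5\theta}{12}<\kappa .
\]
\end{theo}

The same method applies to the counting problem. Let $\NN(Q)$ be the number of $a/q\in K$ with $q\le Q$, and let $\NN_0(Q)$ count those with $\gcd(q,b)=1$. For $K=C$, it was conjectured in \cite{BFR} that $\NN(Q)\ll_\varepsilon Q^{\kappa+\varepsilon}$. We refer to Chow, Varj\'u and Yu \cite{CVY} for upper bounds in missing-digit sets, and to Daviaud \cite{Dav} for denominators with few prime factors. The best lower bounds known to us are
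\[
\NN(Q)\gg Q^\kappa\log Q\qquad\text{and}\qquad\NN_0(Q)\gg Q^\kappa,
\]
due to Rahm, Solomon, Trauthwein and Weiss \cite{RSTW}. These authors left open whether $Q^\kappa$ is the true order of the purely periodic count, and they pointed to the divisors of $3^\ell-1$ as a possible source of fluctuations. We prove that the fluctuations exceed every power of $\log Q$.

\begin{theo}\label{count}
If $\kappa>2/5$ and $A\ge1$, then
\[
\NN_0(Q)\ge Q^\kappa\exp\big((\log\log Q)^A\big)
\]
for arbitrarily large $Q$. If $\kappa$ and $\theta$ are as in Theorem \ref{double}, then
\[
\NN_0(Q)\ge Q^\kappa\exp\exp\big((\log\log Q)^\theta\big)
\]
for arbitrarily large $Q$.
\end{theo}

This is consistent with the conjecture of \cite{BFR}, but it shows that the factor $Q^\varepsilon$ there cannot be replaced by a power of $\log Q$. We do not determine the correct substitute for \eqref{series}, and we do not decide whether badly approximable points exist at all.

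Our starting point is the work of Chi, He and Wu \cite{CHW} on scaled spectra of $N$-Bernoulli convolutions, which develops that of Dutkay and Haussermann \cite{DH}. There a scaling factor $t$ fails exactly when $tw/(b^\ell-1)$ is a non-zero integer for some digit word $w$ of length $\ell$ \cite[Theorem 2.5]{CHW}. This event is controlled by comparing the order of $b$ modulo $t$ with a covering estimate for the Cantor set, and then using that primes with small order are rare \cite[Section 3]{CHW}.

We use this mechanism in the opposite direction. We collect many of the rare primes, chosen so that their orders divide one integer $\ell$, following Prachar \cite{Pra} and Alford, Granville and Pomerance \cite{AGP}. We then change a few final digits in a block of $\ell$ digits of $x$, so that many of these primes cancel from $w/(b^\ell-1)$. A covering estimate shows that the different ways of doing so seldom overlap. To pass from this to a dimension bound we use the container method \cite{BMS,ST}, in a form due to Campos and Samotij \cite{CS}.

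The rest of the paper is arranged in five sections. Section \ref{secpre} contains three elementary lemmas. Section \ref{secres} bounds the number of residue classes for which no change of digits succeeds. Section \ref{secsuff} turns this bound into a sufficient condition for good approximation, and Section \ref{secproof} verifies that condition and proves the theorems. Section \ref{secthree} returns to the set $C$ and gives an example concerning long periods.

\section{Preliminaries and three elementary lemmas}\label{secpre}

For $\gcd(m,b)=1$, let $O_b(m)$ be the multiplicative order of $b$ modulo $m$. We write $\|y\|$ for the distance from $y$ to $\Z$, and put
\[
\Lambda_n=\D+b\D+\cdots+b^{n-1}\D .
\]
This set consists of $N^n$ integers in $[0,b^n)$. In the first two lemmas, which are standard, $w$ is uniformly distributed on $\Lambda_n$. The first is the covering estimate that we need; compare \cite[Lemma 3.2]{CHW}.

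\begin{lem}\label{cover}
Let $g\ge1$ and $k=\min\{n,\lfloor\log_bg\rfloor\}$. Then $\Prob(w\equiv a\bmod g)\le b^{-\kappa k}$ for every $a\in\Z$.
\end{lem}

\begin{proof}
The lowest $k$ digits of $w$ form an integer in $[0,g)$. They are therefore determined by the other digits and by $w\bmod g$. So the probability is at most $N^{-k}=b^{-\kappa k}$.
\end{proof}

\begin{lem}\label{equi}
There is $c=c(b,\D)>0$ such that, if all prime factors of $g>1$ exceed $b$, then
\[
\left|\Prob(w\equiv a\bmod g)-\frac1g\right|\le\exp\left(-c\left\lfloor\frac n{\lceil\log_bg\rceil}\right\rfloor\right)\qquad\text{for every }a\in\Z.
\]
\end{lem}

\begin{proof}
Let $F(\xi)=N^{-1}\sum_{d\in\D}e^{2\pi id\xi}$. By Fourier inversion on $\Z/g\Z$, the left side is at most the maximum of $\prod_{k=0}^{n-1}|F(sb^k/g)|$ over $s\not\equiv0\pmod g$.

Fix distinct $d,d'\in\D$ and put $y_k=(d-d')sb^k/g$. Then $\|y_k\|\ge1/g$ for all $k$. Moreover $\|y_{k+1}\|=b\|y_k\|$ whenever $\|y_k\|<1/(2b)$. Hence among any $\lceil\log_bg\rceil$ consecutive indices there is one with $\|y_k\|\ge1/(2b)$. For that index,
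\[
|F(sb^k/g)|\le\frac{N-2+2\cos(\pi/2b)}N=:e^{-c}.\qedhere
\]
\end{proof}

The third lemma records the effect of cancellation in a periodic word. Let $x=\sum_{k\ge1}x_kb^{-k}$ with $x_k\in\D$. For integers $\ell>j\ge1$ and $i\ge0$, put
\begin{equation}\label{block}
u_i(x)=\sum_{k=1}^{\ell-j}x_{i+k}\,b^{\ell-k}.
\end{equation}

\begin{lem}\label{cancel}
Let $w\in\Lambda_j$. Suppose that $\gcd(m,b)=1$, $O_b(m)\mid\ell$ and $m\mid u_i(x)+w$. Then
\[
\frac aq=\sum_{k=1}^ix_kb^{-k}+b^{-i}\,\frac{u_i(x)+w}{b^\ell-1}
\]
belongs to $K$, its denominator $q$ divides $b^i(b^\ell-1)/m$, and
\[
\left|x-\frac aq\right|\le\frac{b^j}{mq}.
\]
\end{lem}

\begin{proof}
The number $a/q$ has an expansion with preperiod $x_1\cdots x_i$. Its period consists of $x_{i+1}\cdots x_{i+\ell-j}$ followed by the $j$ digits of $w$. Hence $a/q\in K$ and $|x-a/q|\le b^{-(i+\ell-j)}$. Since $m$ divides both $u_i(x)+w$ and $b^\ell-1$, the denominator is as stated. In particular $b^{-(i+\ell)}\le1/(mq)$.
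\end{proof}

\section{The number of isolated residues}\label{secres}

Throughout this section we fix $\alpha$ and $\eta$ with
\begin{equation}\label{param}
1-\kappa<\alpha<1,\qquad0<\eta<\frac{\alpha+\kappa-1}8,
\end{equation}
and $P$ is sufficiently large in terms of $b$, $\D$, $\alpha$ and $\eta$. Let $\PP$ be any set of $R=\lceil P^\alpha\rceil$ primes in $(P/2,P]$, and put
\begin{equation}\label{param2}
M=\prod_{p\in\PP}p,\qquad r=\lceil P^\eta\rceil,\qquad j=\lceil(1-\eta)r\log_bP\rceil .
\end{equation}
If $m$ is a product of $r$ distinct primes from $\PP$, then
\begin{equation}\label{gain}
\frac m{b^j}\ge\frac1b\left(\frac{P^\eta}2\right)^r\ge e^r .
\end{equation}

We call a residue $u$ modulo $M$ {\it isolated} if, for every $w\in\Lambda_j$, fewer than $r$ primes of $\PP$ divide $u+w$. The aim of this section is the following bound.

\begin{prop}\label{key}
The number of isolated residues is at most $M^{1-\alpha+2\eta}$.
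\end{prop}

Let $V=\{(p,a):p\in\PP,\ a\in\Z/p\Z\}$, so that $|V|\le P^2$. The {\it graph} of an integer $u$ is the set $G(u)=\{(p,u\bmod p):p\in\PP\}$. Define
\[
\I=\{I\subset V:\ |I\cap G(-w)|<r\ \text{ for all }w\in\Lambda_j\}.
\]
The family $\I$ is closed under taking subsets, and $u$ is isolated if and only if $G(u)\in\I$. For $U\subset V$, let $U_\tau$ be the random subset that contains each element of $U$ independently with probability $\tau$. Finally, put
\[
z=P^{1-\kappa+4\eta}.
\]
Then $z<P$, and $r^2/z\to0$ as $P\to\infty$.

We use Janson's inequality in the following form \cite[Theorem 2.14]{JLR}.

\begin{theo}\label{janson}
Let $\mathcal H$ be a non-empty family of $r$-element subsets of $U$. Let $H$ and $H'$ be independent uniform members of $\mathcal H$, and put
\[
\Delta=\E\left[\tau^{-|H\cap H'|}\,\mathbf 1_{\{H\cap H'\ne\emptyset\}}\right].
\]
Then $U_\tau$ contains no member of $\mathcal H$ with probability at most $\exp(-1/(2\Delta))$.
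\end{theo}

\begin{lem}\label{random}
If $U\subset V$, $|U|\ge4rP$ and $z\le\tau|U|\le2z$, then
\[
\Prob(U_\tau\in\I)\le\exp\left(-\frac z{40r^2}\right).
\]
\end{lem}

\begin{proof}
Let $w$ be uniform on $\Lambda_j$, and let $g$ be a product of $t$ distinct primes from $\PP$. Put $t_0=\lceil2/\eta\rceil$. For $1\le t\le t_0$ we have $j/\lceil\log_bg\rceil\gg P^\eta$, so Lemma \ref{equi} gives
\begin{equation}\label{smallt}
\Prob(w\equiv a\bmod g)=\frac{1+O(P^{-3})}g\le2\left(\frac2P\right)^t.
\end{equation}
For $1\le t\le r$, both $b^j$ and $g/b$ are at least $P^{(1-\eta)t}$, so Lemma \ref{cover} gives
\begin{equation}\label{larget}
\Prob(w\equiv a\bmod g)\le P^{-(\kappa-\eta)t}.
\end{equation}

We first show that $G(-w)$ usually meets $U$ in many points. Put
\[
Y=|U\cap G(-w)|,\qquad\nu=\sum_{(p,a)\in U}\frac1p .
\]
Then $4r\le|U|/P\le\nu\le P$. The cases $t=1,2$ of \eqref{smallt} show that
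\[
\E Y=\nu(1+O(P^{-3})),\qquad\E Y^2\le(\nu+\nu^2)(1+O(P^{-3})).
\]
Hence $\E(Y-\nu)^2\le2\nu$, and $\Prob(Y<\nu/2)\le8/\nu\le1/2$. Thus, with $k=\lceil|U|/(2P)\rceil\ge2r$, the set $\Lambda'$ of those $w\in\Lambda_j$ for which $Y\ge k$ contains at least half of $\Lambda_j$.

For each $w\in\Lambda'$ choose a $k$-element set $B_w\subset U\cap G(-w)$. Let $\mathcal H$ consist of the $r$-element subsets of the sets $B_w$. By \eqref{gain}, a member of $\mathcal H$ determines $w$. So a uniform member $H'$ of $\mathcal H$ is obtained by choosing $w\in\Lambda'$ uniformly and then a uniform $r$-element subset of $B_w$.

Let $\rho_t$ denote the right side of \eqref{smallt} if $t\le t_0$, and that of \eqref{larget} if $t>t_0$. For any $t$-element set $S\subset V$ with $1\le t\le r$,
\[
\Prob(S\subset H')\le2\rho_t\left(\frac rk\right)^t\le2\rho_t\left(\frac{2rP}{|U|}\right)^t.
\]
Summing over the non-empty subsets $S$ of $H$, we obtain
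\begin{align*}
\Delta&\le\sum_{t=1}^r\binom rt\tau^{-t}\,2\rho_t\left(\frac{2rP}{|U|}\right)^t
\le2\sum_{t=1}^r\rho_t\left(\frac{2r^2P}z\right)^t\\
&\le4\sum_{t\le t_0}\left(\frac{4r^2}z\right)^t+2\sum_{t>t_0}(3P^{-\eta})^t\le\frac{20r^2}z .
\end{align*}
In the last step we used that the final sum is $O(P^{-2})$, whereas $r^2/z\ge1/P$. No set in $\I$ contains a member of $\mathcal H$, so Theorem \ref{janson} completes the proof.
\end{proof}

The argument for the next lemma is adapted from Campos and Samotij \cite{CS}. We give it in full.

\begin{lem}\label{container}
Let $U\subset V$ with $|U|\ge8rP$. There is a family of at most $P^{12r^3z}$ subsets of $U$, each of size at most $|U|/2$, such that every $I\in\I$ with $I\subset U$ is contained in one of them.
\end{lem}

\begin{proof}
Put $\tau=2z/|U|\le1/2$ and $\delta=r^{-3}$. For $S\subset U$ define
\[
f(S)=\Prob(S\cup U_\tau\in\I),\qquad
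Z(S)=\{v\in U:\ f(S\cup\{v\})>(1-\delta)f(S)\}.
\]
Given $I$, choose a maximal subset $S\subset I$ with $f(S)\le(1-\delta)^{|S|}$. One exists, because the empty set satisfies this inequality. As $S\in\I$, we have
\[
f(S)\ge(1-\tau)^{|U|}\ge e^{-4z},
\]
and hence $|S|\le4r^3z$. So there are at most $(P^2+1)^{4r^3z}\le P^{12r^3z}$ possibilities for $S$. Clearly $S\subset Z(S)$, and maximality gives $I\setminus S\subset Z(S)$. It remains to prove that $Z=Z(S)$ has at most $|U|/2$ elements.

Suppose that $|Z|>|U|/2$. Let $\mathbf A$ have the law of $U_\tau$ conditioned on the event $S\cup U_\tau\in\I$. List $Z$ as $v_1,\ldots,v_n$ and put
\[
\sigma_i=\Prob\big(v_i\in\mathbf A\ \big|\ \mathbf A\cap\{v_1,\ldots,v_{i-1}\}\big).
\]
The conditioning event is preserved when elements of $U_\tau$ are deleted, so $0\le\sigma_i\le\tau$. Moreover
\[
\E\sigma_i=\tau\,\frac{f(S\cup\{v_i\})}{f(S)}>(1-\delta)\tau .
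\]
The function
\[
\phi(\sigma)=\sigma\log\frac\sigma\tau+(1-\sigma)\log\frac{1-\sigma}{1-\tau}
\]
is convex, with $\phi(\tau)=0$ and $\phi(0)\le2\tau$. Hence $\phi(\sigma)\le2(\tau-\sigma)$ on $[0,\tau]$. Let $\mathcal K$ be the relative entropy of the law of $\mathbf A\cap Z$ with respect to the law of $Z_\tau$. By the chain rule,
\[
\mathcal K=\sum_{i=1}^n\E\,\phi(\sigma_i)\le2\delta\tau|Z|\le\frac{4z}{r^3}.
\]
On the other hand, $\mathbf A\cap Z$ always belongs to $\I$. Jensen's inequality and Lemma \ref{random}, applied to $Z$, therefore give
\[
\mathcal K\ge-\log\Prob(Z_\tau\in\I)\ge\frac z{40r^2}.
\]
These two bounds are incompatible for $r>160$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{key}.}
Start with $V$, and apply Lemma \ref{container} repeatedly to every set obtained that has at least $8rP$ elements. The process ends after at most $2\log_2P$ rounds. It produces a family of sets of size less than $8rP$ such that each member of $\I$ lies in one of them. By \eqref{param}, the number of these sets is at most
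\[
\exp\big(O(r^3z\log^2P)\big)=\exp\big(O(P^{1-\kappa+7\eta}\log^2P)\big)\le e^R .
\]
A graph $G(u)$ has one element for each $p\in\PP$. By the inequality of arithmetic and geometric means, a set of size less than $8rP$ contains at most $(8rP/R)^R$ graphs. Since $M\ge(P/2)^R$, the number of isolated residues is at most
\[
\big(8e\,rP^{1-\alpha}\big)^R\le M^{1-\alpha+2\eta}.
\]
This proves the proposition. \qed

\section{A sufficient condition for good approximation}\label{secsuff}

So far the primes were arbitrary. We now require their orders to divide a common integer of moderate size.

\begin{theo}\label{criterion}
Let $\alpha$ and $\eta$ satisfy \eqref{param}, let $\alpha'>\alpha$, and let $\Phi$ be positive and non-decreasing. Suppose that for arbitrarily large $X$ there is a positive integer $L$ such that
\begin{enumerate}
\item[(a)] at least $X^{\alpha'}$ primes $p\le X$ satisfy $p-1\mid L$;
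\item[(b)] $\log\Phi\big(b^{(LX)^5}\big)<X^{\alpha\eta}$.
\end{enumerate}
Then:
\begin{enumerate}
\item[(i)] $\dim_H(K\setminus W(\Phi))\le1-\alpha+2\eta$;
\item[(ii)] $\NN_0(Q)\ge\frac12(Q\,\Phi(Q))^\kappa$ for arbitrarily large $Q$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $X$ tend to infinity along a sequence for which (a) and (b) hold. Some interval $(P/2,P]$ with $P\le X$ contains at least $X^\alpha+1$ of the primes in (a). In particular $P\ge X^\alpha$. Let $\PP$ consist of $\lceil P^\alpha\rceil$ of these primes, and define $M$, $r$, $j$ by \eqref{param2}. Put
\[
\ell=L\lceil X\rceil^2,\qquad h=\lfloor\log_bM\rfloor,\qquad\gamma=1-\alpha+2\eta .
\]
Then $j+h<\ell$ and $\gamma<\kappa$. Fermat's little theorem gives $O_b(m)\mid\ell$ for every $m\mid M$. By (b),
\begin{equation}\label{phi}
\Phi\big(b^{2\ell^2}\big)<e^r .
\end{equation}

We shall use the following observation twice. The integer $u_i(x)$ in \eqref{block} is $b^j$ times the integer with digits $x_{i+1}\cdots x_{i+\ell-j}$. The last $h$ of these digits form an integer in $[0,M)$, and $b$ is invertible modulo $M$. So Proposition \ref{key} implies:

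\medskip
\noindent$(*)$ {\it Given $x_1,\ldots,x_{i+\ell-j-h}$, at most $M^\gamma$ choices of the next $h$ digits make $u_i(x)$ isolated.}
\medskip

(i) Let $E_X$ be the set of irrational $x\in K$ such that $u_i(x)$ is isolated for all $i\in\{h,2h,\ldots,\ell h\}$. Suppose that $x\in K\setminus E_X$ is irrational. For one of these $i$ and some $w\in\Lambda_j$, the integer $u_i(x)+w$ is divisible by a product $m$ of $r$ primes from $\PP$. By Lemma \ref{cancel}, \eqref{gain} and \eqref{phi}, there is $a/q\in K$ with $q\le b^{2\ell^2}$ and
\[
\left|x-\frac aq\right|\le\frac{e^{-r}}q<\frac1{q\,\Phi(q)}.
\]
If this happens for infinitely many $X$, then infinitely many distinct fractions occur, because $r\to\infty$ and $x$ is irrational. Therefore $K\setminus W(\Phi)$ is contained in the union of a countable set and
\[
\bigcup_{X_0}\ \bigcap_{X\ge X_0}E_X .
\]

Apply $(*)$ successively for $i=h,2h,\ldots,\ell h$. It follows that the first $\ell-j+\ell h$ digits of a point of $E_X$ can be chosen in at most $N^\ell M^{\gamma\ell}$ ways. So $E_X$ is covered by that many intervals of length at most $b^{-\ell h}\le(b/M)^\ell$. For every $s>\gamma$,
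\[
N^\ell M^{\gamma\ell}(b/M)^{s\ell}=\big(Nb^sM^{\gamma-s}\big)^\ell\longrightarrow0 .
\]
Thus each of the intersections above has dimension at most $\gamma$, and (i) follows.

(ii) Take $i=0$. By $(*)$, the proportion of words $x_1\cdots x_{\ell-j}$ for which $u_0$ is isolated is at most $M^\gamma N^{-h}\le NM^{\gamma-\kappa}\le1/2$. For each of the other words, Lemma \ref{cancel} and \eqref{gain} give a point $(u_0+w)/(b^\ell-1)$ of $K$. Its denominator is coprime to $b$ and is at most
\[
Q:=b^{\ell-j}e^{-r}.
\]
Different words give different integers $u_0+w$. Hence, by \eqref{phi},
\[
\NN_0(Q)\ge\tfrac12N^{\ell-j}=\tfrac12(Qe^r)^\kappa\ge\tfrac12(Q\,\Phi(Q))^\kappa .
\]
Finally, $Q\to\infty$ because $\ell\ge P^2$.
\end{proof}

\section{Questions \ref{q1} and \ref{q2} for the set $T(b,\D)$}\label{secproof}

It remains to find small integers with many divisors of the form $p-1$. We follow Prachar's idea \cite{Pra} of writing $p=dk+1$ and selecting a popular value of $k$. Two known results on primes in arithmetic progressions are needed.

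A sequence $(\lambda_d)$ is {\it triply well factorable of level $D$} if, whenever $D=D_1D_2D_3$ with all $D_i\ge1$, it is the Dirichlet convolution of three sequences that are bounded by $1$ in modulus and supported on $[1,D_1]$, $[1,D_2]$ and $[1,D_3]$, respectively. As usual, $\pi(X;d,1)$ counts the primes $p\le X$ with $p\equiv1\pmod d$. The first result is due to Maynard \cite[Theorem 1.1]{May}.

\begin{theo}\label{maynard}
Let $0<\vartheta<3/5$ and $A>0$. If $(\lambda_d)$ is triply well factorable of level $X^\vartheta$, then
\[
\sum_d\lambda_d\left(\pi(X;d,1)-\frac{\pi(X)}{\varphi(d)}\right)\ll_{\vartheta,A}\frac X{(\log X)^A}.
\]
\end{theo}

The second is due to Alford, Granville and Pomerance. It is \cite[Theorem 3.1]{AGP}, with the range of $B$ established in \cite[Section 2]{AGP}.

\begin{theo}\label{agp}
Let $0<B<5/12$. There is $c_B>0$ such that the following holds for all $X$ sufficiently large in terms of $B$. Let $L_0$ be a squarefree integer whose prime factors are at most $X^{(1-B)/2}$ and have reciprocal sum at most $(1-B)/32$. Then, for some positive integer $k\le X^{1-B}$,
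\[
\#\{d\mid L_0:\ dk+1\le X,\ dk+1\text{ prime}\}\ge\frac{c_B}{\log X}\,\#\{d\mid L_0:\ d\le X^B\}.
\]
\end{theo}

\begin{lem}\label{pool1}
Let $0<\alpha'<3/5$ and $\beta>0$. For all large $X$ there is a positive integer $L$ with $\log L\le X^\beta$ such that $p-1\mid L$ for at least $X^{\alpha'}$ primes $p\le X$. If {\rm(S)} holds, the same is true for every $\alpha'<1$.
\end{lem}

\begin{proof}
Fix $\vartheta\in(\alpha',3/5)$, and choose an integer $s$ so large that $\vartheta s/(s+2)>\alpha'$ and $\vartheta/(s+2)<\beta$. Put $y=X^{\vartheta/(s+2)}$. Let $(\lambda_d)$ be the indicator function of the products $d=v_1\cdots v_s$, where $v_i$ is a prime in $(2^{-i}y,2^{1-i}y]$.

If $D_1D_2D_3=X^\vartheta=y^{s+2}$, then $\sum_{n=1}^3\lfloor\log_yD_n\rfloor\ge s$. So the $s$ intervals can be divided into three groups, of which the $n$th has at most $\lfloor\log_yD_n\rfloor$ members. The intervals are disjoint, so the three corresponding convolutions take only the values $0$ and $1$. Hence $(\lambda_d)$ is triply well factorable of level $X^\vartheta$.

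The prime number theorem gives $\sum_d\lambda_d/\varphi(d)\gg(\log X)^{-s}$. By Theorem \ref{maynard},
\[
\sum_d\lambda_d\,\pi(X;d,1)\gg\frac X{(\log X)^{s+1}}.
\]
Each pair $(d,p)$ counted here has $p=dk+1$ with $k\ll X/y^s$. So one value of $k$ occurs for $\gg y^s(\log X)^{-s-1}$ values of $d$, and these give at least $X^{\alpha'}$ distinct primes. Let $L$ be $k$ times the product of all primes up to $y$. Then $\log L\le\log X+2y\le X^\beta$.

Under (S), let $L$ be the product of $v^{\lfloor\log_vX\rfloor}$ over the primes $v\le X^{\beta/2}$. Then $\log L\le X^{\beta/2}\log X$, and $p-1\mid L$ for $X^{1-o(1)}$ primes $p\le X$.
\end{proof}

\begin{lem}\label{pool2}
Let $0<\theta'<1$ and $0<\alpha'<5(1-\theta')/12$. For all large $X$ there is a positive integer $L$ with $\log L\le(\log X)^{1/\theta'}$ such that $p-1\mid L$ for at least $X^{\alpha'}$ primes $p\le X$.
\end{lem}

\begin{proof}
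Choose $B<5/12$ with $B(1-\theta')>\alpha'$. Put $y=(\log X)^{1/\theta'}$, and let $L_0$ be the product of the primes in $(y/2,y]$. Their number is $n\sim y/(2\log y)$ and their reciprocal sum tends to $0$, so Theorem \ref{agp} applies. With $s=\lfloor B\log X/\log y\rfloor$,
\[
\#\{d\mid L_0:\ d\le X^B\}\ge\binom ns\ge\left(\frac{y^{1-\theta'}}3\right)^s=X^{B(1-\theta')-o(1)}.
\]
Take $L=kL_0$, where $k$ is given by Theorem \ref{agp}. Then $\log L\le\log X+(1/2+o(1))y\le y$.
\end{proof}

We now prove the results of the introduction. To check condition (b) of Theorem \ref{criterion}, we use that for large $X$
\begin{equation}\label{loglog}
\log\log b^{(LX)^5}\le6\log(LX).
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
If $\kappa\le2/5$, the unconditional assertion holds with $E=K$. Suppose that $\kappa>2/5$. Fix $A\ge1$ and let $\Phi(q)=\exp((\log\log q)^A)$. Choose $1-\kappa<\alpha<\alpha'<3/5$, then $\eta$ as in \eqref{param}, and then $0<\beta<\alpha\eta/A$.

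The integer $L$ of Lemma \ref{pool1} satisfies condition (a). By \eqref{loglog},
\[
\log\Phi\big(b^{(LX)^5}\big)\le(7X^\beta)^A<X^{\alpha\eta}
\]
for large $X$, which is condition (b). Hence $\dim_H(K\setminus W(\Phi))\le1-\alpha+2\eta$. Letting $\alpha\to3/5$ and $\eta\to0$, we obtain the bound $2/5$. We take for $E$ the union of the sets $K\setminus W(\Phi)$ over all positive integers $A$.

Under (S), the same argument applies for every $\kappa>0$, and we may let $\alpha\to1$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{coromain}.}
For all $c,A>0$, the function $\exp((\log\log q)^2)$ eventually exceeds $c(\log q)^A$. Hence $E$ contains $K\setminus W(c(\log q)^A)$, and in particular it contains all badly approximable points. Also $\mu(E)=0$, since $\dim_HE<\kappa$. For $K=C$ we have $\kappa=\log2/\log3>2/5$, and \eqref{series} converges for $\Phi(q)=(\log q)^A$ as soon as $A>2/\kappa$. \qed

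\medskip
\noindent{\bf Proof of Theorem \ref{double}.}
The hypothesis says that $1-\kappa<5(1-\theta)/12$. Choose $\theta'>\theta$, $\alpha$ and $\alpha'$ with
\[
1-\kappa<\alpha<\alpha'<\frac{5(1-\theta')}{12},
\]
and choose $\eta$ as in \eqref{param}. The integer $L$ of Lemma \ref{pool2} satisfies (a). By \eqref{loglog},
\[
\log\Phi\big(b^{(LX)^5}\big)\le\exp\big(7(\log X)^{\theta/\theta'}\big)=X^{o(1)},
\]
so (b) holds as well. We apply Theorem \ref{criterion}(i), and let $\theta'\to\theta$, $\alpha\to5(1-\theta)/12$ and $\eta\to0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{count}.}
The hypotheses of Theorem \ref{criterion} have just been verified for both families of functions $\Phi$. Apply part (ii) of that theorem with $A+1$ in place of $A$, or with a slightly larger admissible $\theta$. This change absorbs the factor $1/2$ and the exponent $\kappa$ on $\Phi(Q)$. \qed

\section{The classical case ($b=3$)}\label{secthree}

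For $K=C$, the inequality $3^{17}<2^{27}$ shows that $17/27<\kappa$. So $\theta=1/9$ is admissible in Theorems \ref{double} and \ref{count}.

\begin{coro}
For all $x\in C$ outside a set of dimension at most $17/27$, and hence for $\mu$-almost all $x$, there are infinitely many $a/q\in C$ with
\[
\left|x-\frac aq\right|<\frac1{q\exp\exp\big((\log\log q)^{1/9}\big)}.
\]
Moreover $\NN_0(Q)\ge Q^\kappa\exp\exp((\log\log Q)^{1/9})$ for arbitrarily large $Q$.
\end{coro}

We close with a related point. The heuristics in \cite{FS,RSTW} suggest that the period of a rational $a/q\in C$ might be $O(\log q)$, and the computations in \cite{RSTW} found it to be less than $3\log_3q$ for $3\le q<3^{10}$. The following elementary example shows that no power of $\log q$ bounds the period.

\begin{exam}
There are infinitely many $a/q\in C$ with $3\nmid q$ and
\[
O_3(q)\ge\exp\big((\log q)^{1/3}\big).
\]
\end{exam}

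\begin{proof}
Let $p_1,\ldots,p_k$ be the first $k$ primes, and put
\[
\frac aq=\sum_{i=1}^k\frac{2\cdot3^{i-1}}{3^{kp_i}-1}.
\]
The $i$th term has the ternary digit $2$ in the positions $n\equiv1-i\pmod{kp_i}$, and the digit $0$ elsewhere. Different terms use different classes modulo $k$, so $a/q\in C$.

The expansion of $a/q$ is purely periodic with period $O_3(q)$. The shift by $kO_3(q)$ preserves both this expansion and each class modulo $k$. Hence $p_i\mid O_3(q)$ for all $i$, and so $\log O_3(q)\gg k\log k$. On the other hand,
\[
\log q\le k^2p_k\log3\ll k^3\log k .
\]
The assertion follows on letting $k\to\infty$.
\end{proof}

\end{document}
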